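\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}

\title{Packing Piercing Regions in the Plane:\\ A Subpolynomial Approximation in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a set of $n$ weighted polygonal regions in the plane. A \emph{packing} is a set of pairwise disjoint regions of $\Gamma$. Good packings can be found efficiently when the regions are non-piercing. Much less is known when they may pierce one another. Even for unweighted line segments, the best known polynomial-time approximation ratio has been $n^{\varepsilon}$, where the degree of the polynomial grows as $\varepsilon$ tends to $0$ (Fox and Pach, SODA '11). We give a deterministic polynomial-time algorithm with ratio $2^{O(\sqrt{\log n}\,\log\log n)}=n^{o(1)}$. It allows arbitrary weights, and applies to all connected polygonal regions that meet every vertical line in an interval. These include line segments, convex polygons and $x$-monotone paths, with no bound on the number of times two boundaries cross. The algorithm reduces the problem, in $O(\sqrt{\log n})$ rounds, to instances small enough for a quasi-polynomial algorithm. We also give applications to coloring and to plane subgraphs of geometric graphs.
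\end{abstract}

\section{Introduction}
\label{sec:intro}

Choosing a heaviest set of pairwise disjoint objects from a given collection is one of the basic optimization problems in Computational Geometry. It is the Maximum Weight Independent Set problem in the intersection graph of the objects, and it is NP-hard already for line segments~\cite{KN90}. How well we can approximate it depends on the way two objects may overlap.

A set of regions is \emph{non-piercing} if the difference of any two of them is connected. Pseudodisks are the standard example. For them, Chan and Har-Peled~\cite{CH12} obtained a PTAS in the unweighted case and a constant ratio in the weighted case. The planar supports of Raman and Ray~\cite{RR20} give approximation schemes for several unweighted packing and covering problems with non-piercing regions. Dalal, Gangopadhyay, Raman and Ray~\cite{DGRR24} extended the sweeping theorem of Snoeyink and Hershberger~\cite{SH90} to non-piercing regions, motivated in part by the view that this condition is what makes such problems tractable. Banik, Raman and Ray~\cite{BRR26} go a step further and treat the amount of piercing as a parameter.

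This leads to the question of what can be done when piercing is unrestricted. If the edges of the objects have few directions, a good deal is known. Unweighted axis-parallel rectangles admit a constant ratio~\cite{Mit21}, as do unweighted convex polygons with a bounded number of edge directions~\cite{GHMT24}. For arbitrary polygons, Adamaszek, Har-Peled and Wiese~\cite{AHW19} gave a \emph{quasi-polynomial} time approximation scheme; see~\cite{BC26} for a recent scheme of this kind for abstract graphs.

In polynomial time, the picture for arbitrary directions is very different. Agarwal and Mustafa~\cite{AM06} obtained the ratio $n^{1/2+o(1)}$ for unweighted segments. Fox and Pach~\cite{FP11} improved this to $n^{\varepsilon}$, for curves that cross pairwise a bounded number of times. Cslovjecsek, Pilipczuk and W\k{e}grzycki~\cite{CPW24} obtained the ratio $\mathrm{OPT}^{\varepsilon}$ for arbitrary unweighted polygons. In both of the last two algorithms, the exponent of the running time tends to infinity as $\varepsilon\to0$. As far as we know, no polynomial-time algorithm with ratio $n^{o(1)}$ was known, even for segments.

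We give such an algorithm. We drop the non-piercing condition, and ask only that a vertical sweep line meet each region in an interval. Such a region is called \emph{vertically convex}. Our main result is the following.

\begin{theorem}[Packing vertically convex regions]
\label{thm:main}
Let $\Gamma$ be a set of $n$ weighted, connected, vertically convex polygonal regions with total input size $N$. For any integer $b$ with $\log\log n\le b\le\log n$, a packing whose weight is within a factor $(\log n)^{O(\log n/b)}$ of the maximum can be computed deterministically in time $2^{O(b^2)}N^{O(1)}$.

In particular, the ratio $2^{O(\sqrt{\log n}\,\log\log n)}$ can be achieved in polynomial time.
\end{theorem}

The quasi-polynomial scheme of~\cite{AHW19} separates an optimal packing along curves made from its own members. It has to guess many of these members at once, each from among $n$ possibilities. We avoid this by replacing them with stand-ins taken from a fixed set of about $2^b$ input regions. A member of the optimal packing has a stand-in as long as a $2^{-b}$ fraction of the input resembles it. If it has none, then the regions that resemble it form a subproblem that is $2^b$ times smaller. We cut the optimal packing at the last scale at which stand-ins exist, and recurse on the small subproblems that appear at the next scale. Every subproblem is described by a constant number of regions, so there are only polynomially many of them.

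Several ingredients come from earlier work. The reduction to regions crossed by one line is standard~\cite{AKS98,AM06}. Fox and Pach~\cite{FP11} already pay a loss in the ratio for a drop in the number of input objects. Chuzhoy and Ene~\cite{CE16} reduce the number of cuts for rectangles by aligning them with coarse grids. Our quasi-polynomial subroutine is a variant of the algorithm in~\cite{AHW19}, and we use random sampling in the manner of Clarkson and Shor~\cite{CS89}. The new parts are the stand-ins, and the argument that one scale provides both stand-ins and small subproblems.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:states} describes the subproblems and the algorithm, and Section~\ref{sec:tracks} contains the two basic constructions used in its analysis. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}, and give the quasi-polynomial subroutine in Section~\ref{sec:quasi}. Applications appear in Section~\ref{sec:applications} and open questions in Section~\ref{sec:conclusion}.

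\section{Preliminaries}
\label{sec:prelim}

By a \emph{region} we mean a connected finite union of points, closed segments and closed triangles, with rational coordinates, that meets every vertical line in a (possibly empty) interval. Weights are positive. Logarithms are to base $2$, and $L=\lceil\log n\rceil$. We assume that $n$ exceeds a suitable constant.

\smallskip\noindent{\bf General position.}
We enlarge each region by taking its Minkowski sum with a tiny axis-parallel square, using a different size for each region. We then tilt outwards any vertical edges other than the leftmost and the rightmost. This can be done with polynomially many bits and creates no new intersecting pair. Each region $o$ now has the form
\[
o=\{(x,y):\ \ell(o)\le x\le r(o),\ f_o(x)\le y\le g_o(x)\},
\]
where $f_o<g_o$ are continuous and piecewise linear. We call $\ell(o)$ and $r(o)$ the \emph{end coordinates} of $o$. We may assume that all $2n$ of them are distinct.

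\smallskip\noindent{\bf Spines and trapezoids.}
The \emph{spine} of $o$ is the graph of $(f_o+g_o)/2$. Fix a box that contains all regions in its interior. We count its top and bottom sides as spines, and the $x$-coordinates of its other sides as end coordinates. A \emph{trapezoid} is the closed set between two spines over the interval between two distinct end coordinates, where one spine is strictly below the other on this interval. There are $O(n^4)$ trapezoids.

\smallskip\noindent{\bf Decompositions.}
Let $I$ be a packing and $J\subseteq I$. A set $O$ of \emph{obstacles} for $J$ is one of the following:
\begin{enumerate}[(i)]
\item a set of spines of regions in $I\setminus J$, or
\item a set of trapezoids with disjoint interiors that meet no region of $J$, and whose tops and bottoms lie on spines of $I$ or on the box.
\end{enumerate}
Let $S\subseteq J$, and sweep the box with a vertical line. The obstacles and the spines of $S$ cut the line into free intervals. We label each free interval of positive length by the two elements that bound it. A maximal run of intervals with the same label sweeps out a trapezoid, which we call \emph{free}. Labels change only where an element starts or ends, so there are $O(|S|+|O|+1)$ free trapezoids. Together with the trapezoids in $O$, if any, they tile the box. This tiling is the \emph{decomposition} by $S$ and $O$.

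The next lemma is a standard sampling bound~\cite{CS89}, adapted to regions of positive height.

\begin{lemma}
\label{lem:sample}
Let $S$ contain each region of $J$ independently with probability $p$, and let $h>0$. The probability that some free trapezoid meets more than $h+4$ regions of $J$ is $O\bigl((p|J|+|O|+1)^4e^{-ph}\bigr)$.
\end{lemma}
\begin{proof}
Let $\tau$ be a trapezoid whose top and bottom lie on spines of $I$ or on the box, and suppose that $o\in J$ contains a point of $\tau$. The vertical segment from this point to the spine of $o$ lies in $o$. It cannot meet the spine of another region of $I$, so the spine of $o$ meets $\tau$. At most four such spines miss the interior of $\tau$: the top, the bottom, and one ending on each vertical side. Thus, if $\tau$ meets more than $h+4$ regions of $J$, then more than $h$ of their spines enter its interior. If $\tau$ is free, none of these is sampled.

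A free trapezoid is specified by a top, a bottom and two end coordinates. Each of these comes from a region of $S$, an obstacle or the box. There are $O(|J|^d(|O|+1)^{4-d})$ specifications that use exactly $d$ regions of $J$. If such a specification describes a trapezoid as above, it yields a free trapezoid with probability at most $p^d(1-p)^h$. We sum over $0\le d\le4$.
\end{proof}

\smallskip\noindent{\bf Stabbed instances.}
A set of regions is \emph{stabbed} if some vertical line, through no end coordinate, meets all of them.

\begin{lemma}
\label{lem:stab}
A $\rho$-approximation algorithm for unweighted stabbed instances with at most $n$ regions gives an $O(\rho\log^2n)$-approximation algorithm for weighted instances with $n$ regions, with polynomial overhead.
\end{lemma}
\begin{proof}
Let $w$ be the largest weight. Discarding the regions lighter than $w/n$ at most halves the optimum. The others fall into $O(\log n)$ classes, with weights within a factor $2$ in each class. So it suffices to treat each class as unweighted.

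In a class, choose a vertical line with half of the end coordinates on each side. The regions that meet it form a stabbed instance. At most half of the regions lie entirely on each side, and we recurse on the two sides. The recursion has $O(\log n)$ levels. Instances on the same level are separated by vertical lines, so their packings can be combined. We return the best level of the best class.
\end{proof}

We will use the following subroutine, which is proved in Section~\ref{sec:quasi}.

\begin{theorem}
\label{thm:quasi}
Given $m$ weighted regions of total size $N$, a packing whose weight is within a factor $(\log 2m)^{O(1)}$ of the maximum can be computed deterministically in time $m^{O(\log m)}N^{O(1)}$.
\end{theorem}

\section{States and Cells}
\label{sec:states}

From now until the proof of Theorem~\ref{thm:main}, $\Gamma$ is an unweighted set of at most $n$ regions stabbed by the line $x=0$. We call this line the \emph{axis}. Put $M=2^b$.

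Suppose that a region $o$ does not meet the spine of a region $v$. The part of $o$ over their common $x$-range is connected, so it is entirely above or entirely below this spine. We say accordingly that $o$ is \emph{above} or \emph{below} $v$. The members of a packing are linearly ordered by this relation, in the order in which they meet the axis.

\smallskip\noindent{\bf States.}
Let $B,U\subseteq\Gamma$ have at most three regions each, and let $J_\ell,J_r$ be closed intervals whose endpoints are end coordinates. The set of all $o\in\Gamma$ such that
\begin{itemize}
\item $o$ is above every region of $B$ and below every region of $U$, and
\item $\ell(o)\in J_\ell$ and $r(o)\in J_r$,
\end{itemize}
is called a \emph{state}. We say that $B\cup U$ \emph{defines} it. There are $n^{O(1)}$ states. The set $\Gamma$ is a state, and so is every single region, in both cases with $B=U=\emptyset$.

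\smallskip\noindent{\bf Nets.}
Let $P$ be a state with $|P|\ge2$. A state $Q\subseteq P$ is \emph{small} if $|Q|\le\max\{1,|P|/M\}$, and \emph{large} otherwise. A \emph{net} of $P$ is a set $R\subseteq P$ that has a member in every large state $Q\subseteq P$. In any family of large states, some region of $P$ belongs to at least a $1/M$ fraction of them. Hence the greedy algorithm finds a net of size $O(M\log n)$ in polynomial time. We fix this net for each $P$.

\smallskip\noindent{\bf Cells and hulls.}
A \emph{cell} of $P$ is the set of all $o\in P$ that satisfy a list of conditions of the following kinds:
\begin{itemize}
\item at most $32$ conditions ``$o$ is above $h$'' or ``$o$ is below $h$'', with $h\in R$;
\item at most one condition $\ell(o)\ge\ell(h)$ and at most one condition $r(o)\le r(h)$, with $h\in R$.
\end{itemize}
In particular, $P$ is a cell. There are only $(M\log n)^{O(1)}$ cells.

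The \emph{hull} of a nonempty cell $C$ is the union of all vertical segments whose endpoints lie in regions of $C$. Since these regions all meet the axis, the hull is connected. It is therefore a region, and it can be computed in polynomial time.

\smallskip\noindent{\bf The algorithm.}
We compute a packing $A(P)\subseteq P$ for every state $P$, in order of increasing size. If $|P|\le1$, we put $A(P)=P$. Otherwise we do the following.
\begin{enumerate}[(i)]
\item \emph{Weigh the cells:} for each nonempty cell $C$ of $P$, choose a small state $Q_C\subseteq C$ that maximizes $|A(Q_C)|$. Give the hull of $C$ the weight $|A(Q_C)|$.
\item \emph{Pack the hulls:} apply Theorem~\ref{thm:quasi} to these weighted hulls.
\item \emph{Combine:} let $A(P)$ be the union of the sets $A(Q_C)$ over the chosen cells.
\end{enumerate}
The output is $A(\Gamma)$.

\begin{lemma}
\label{lem:time}
Each $A(P)$ is a packing, and the algorithm runs in time $2^{O(b^2)}N^{O(1)}$. Step~$(ii)$ has approximation ratio $L^{O(1)}$.
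\end{lemma}
\begin{proof}
Every nonempty cell contains a one-element state, which is small. Small states have fewer regions than $P$, so they have already been processed. The regions of $A(Q_C)$ lie in the hull of $C$, and the chosen hulls are disjoint. By induction, $A(P)$ is a packing.

Since $b\ge\log\log n$, the number of cells of $P$ is $2^{O(b)}$. By Theorem~\ref{thm:quasi}, step~$(ii)$ takes time $2^{O(b^2)}N^{O(1)}$ and has ratio $b^{O(1)}\le L^{O(1)}$. The number of states, and all other work, is polynomial.
\end{proof}

\section{Tracks and Fences}
\label{sec:tracks}

Fix a maximum packing $I_0\subseteq\Gamma$. A state is \emph{proper} if it can be defined by regions of $I_0$. In this section, $P$ is a proper state with $|P|\ge2$, defined by a set $D\subseteq I_0$, and $I=I_0\cap P$. Note that $|D|\le6$ and $D\cap P=\emptyset$. We fix a set $S\subseteq I$ and consider the decomposition by the spines of $S\cup D$.

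\smallskip\noindent{\bf Tracks.}
A region is \emph{clear} if it meets no spine of $S\cup D$. For example, all regions of $I\setminus S$ are clear. The \emph{track} of a clear region is the set of free trapezoids whose interiors it meets. The \emph{root} of the track is the trapezoid in which the region meets the axis.

\begin{observation}
\label{obs:track}
Tracks have the following properties.
\begin{enumerate}[(i)]
\item A given root belongs to at most $\lambda^2$ tracks that have at most $\lambda$ trapezoids.
\item Let $G$ be a nonempty set of clear regions with the same track $T$. Let $o$ be a clear region with the same root. If $\ell(o)$ lies between the smallest and the largest left end coordinate in $G$, and likewise for $r(o)$, then $o$ has track $T$.
\item Clear regions with disjoint tracks are disjoint, and are ordered as their roots are.
\end{enumerate}
\end{observation}

To see this, recall that the spines of $S\cup D$ are disjoint and all cross the axis. The root tells us which of them are below a clear region and which are above it. At any $x$, the region lies between the nearest spines of the two kinds that extend to $x$. So the root determines a chain of trapezoids to its right and a chain to its left. The track consists of the root and an initial part of each chain, and these parts are determined by $r(o)$ and $\ell(o)$. This gives $(i)$ and $(ii)$. For $(iii)$, two clear regions with a common point both meet the interior of a trapezoid containing that point.

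A track may involve many spines. The next lemma shows that it can still be imposed by a state, at the cost of two regions.

\begin{lemma}
\label{lem:trackstate}
Let $G$ be the set of all regions of $I\setminus S$ with a given track $T$, and suppose that $G\neq\emptyset$. There is a proper state $Q(T)\subseteq P$ that contains all of $G$ except its lowest and highest members, and in which every region is clear and has track $T$.
\end{lemma}
\begin{proof}
Let $v$ and $u$ be the lowest and highest members of $G$. Let $\tau_\ell$ and $\tau_r$ be the leftmost and rightmost trapezoids of $T$. Let $B$ consist of $v$ and the regions whose spines form the bottoms of $\tau_\ell$ and $\tau_r$. Define $U$ in the same way from $u$ and the tops. Sides of the box are omitted. Let $J_\ell$ and $J_r$ be the smallest intervals containing the left and the right end coordinates of $G$. These data define a proper state $Q(T)$, which contains $G\setminus\{u,v\}$.

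Let $o\in Q(T)$, and let $w\in S\cup D$ be below $v$. We show that $o$ is above $w$. Take $x\ge0$ in the ranges of both $o$ and $w$. If $x\le r(v)$, then at $x$ the region $o$ is above the spine of $v$, which is above that of $w$. Otherwise $r(v)<x\le r(o)$, so $x$ is inside the range of $\tau_r$. The bottom of $\tau_r$ is the highest spine of $S\cup D$ that is below $v$ and extends to $x$. As $o$ is above this spine, it is above that of $w$ at $x$. The case $x\le0$ is symmetric. In the same way, $o$ is below every region of $S\cup D$ that is above $u$.

No region of $S\cup D$ lies between $v$ and $u$, since these two have the same root. Hence $o$ is clear and has that root. It has track $T$ by Observation~\ref{obs:track}$(ii)$. Finally, $o$ is on the same side of each region of $D$ as $v$ is, and $J_\ell,J_r$ are contained in the intervals that define $P$. Thus $o\in P$.
\end{proof}

\smallskip\noindent{\bf Fences.}
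We next show that if disjoint tracks contain members of the net $R$ of $P$, then these members can fence off a constant fraction of the tracks.

\begin{lemma}
\label{lem:fence}
Let $T_1,\dots,T_m$ be pairwise disjoint tracks. For each $i$, let $h_i,h_i'\in R$ be clear regions with track $T_i$, and put $r_i=r(h_i)$ and $\ell_i=\ell(h_i')$. Then there are a set $F$ of at least $m/34$ indices and cells $C_i$, for $i\in F$, such that:
\begin{enumerate}[(i)]
\item $C_i$ contains every clear region of $P$ that has track $T_i$ and whose $x$-range lies in $[\ell_i,r_i]$, and
\item the hulls of the nonempty cells $C_i$ are pairwise disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
Number the tracks from bottom to top along the axis. Call two indices $i<j$ \emph{adjacent} if $r_k<\min\{r_i,r_j\}$ for all $k$ with $i<k<j$, or if $\ell_k>\max\{\ell_i,\ell_j\}$ for all such $k$.

Charge a pair of the first kind to the index with the smaller value of $r$. The other index of the pair is the nearest one, above or below, with a larger value. So each index is charged at most twice, and there are at most $2m$ pairs of this kind. The same bound holds for the second kind. The adjacency graph therefore has average degree at most $8$. At least half of the indices have degree at most $16$, and among these we choose an independent set $F$ of size at least $m/34$.

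For $i\in F$, let $C_i$ consist of the regions $o\in P$ with $\ell(o)\ge\ell_i$ and $r(o)\le r_i$ that are above $h_k$ and $h_k'$ for every adjacent $k<i$, and below $h_k$ and $h_k'$ for every adjacent $k>i$. This is a cell, and $(i)$ follows from Observation~\ref{obs:track}$(iii)$.

For $(ii)$, let $i<j$ be in $F$, and let $x$ be in the ranges of both hulls. By symmetry, assume $x\ge0$, so that $x\le\min\{r_i,r_j\}$. Let $k$ be the least index greater than $i$ with $r_k\ge x$. Let $k'$ be the greatest index less than $j$ with $r_{k'}\ge x$. Then $k$ is adjacent to $i$, and $k'$ is adjacent to $j$. Since $i$ and $j$ are not adjacent, $i<k\le k'<j$.

At $x$, the hull of $C_i$ is strictly below the spine of $h_k$, and the hull of $C_j$ is strictly above the spine of $h_{k'}$. The first of these spines is equal to or below the second. So the two hulls have no common point at $x$.
\end{proof}

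\section{Packing Vertically Convex Regions}
\label{sec:main}

The following lemma shows that step~$(ii)$ of the algorithm always has a good solution available. We write $X\lesssim Y$ if $X\le L^{c}\,Y$ for an absolute constant $c$.

\begin{lemma}
\label{lem:structure}
Let $P$ be a proper state with $|P|\ge2$, and let $I=I_0\cap P$ be nonempty. There are nonempty cells $C_i$ of $P$ with pairwise disjoint hulls, and small proper states $P_i\subseteq C_i$, such that
\[
\sum_i|I_0\cap P_i|\gtrsim|I|.
\]
\end{lemma}
\begin{proof}
Let $s=|I|$. If $s<2L^{11}$, we take the cell $P$ and one region of $I$. Assume therefore that $s\ge2L^{11}$. A \emph{scale} is a power of two $q$ with $L^{11}\le q\le s$. There is at least one scale, and there are at most $L$.

\smallskip\noindent{\bf The decompositions.}
Give each region of $I$ an independent uniform number in $[0,1]$. Let $S_q$ be the set of regions whose number is at most $1/q$. These samples are nested: $S_{2q}\subseteq S_q$. At scale $q$ we use the decomposition by the spines of $S_q\cup D$, where $D\subseteq I_0$ defines $P$.

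Apply Markov's inequality, and Lemma~\ref{lem:sample} with $p=1/q$ and $h=5qL$. With positive probability, both of the following hold at every scale, and we fix such an outcome.
\begin{enumerate}[(a)]
\item $|S_q|\le4Ls/q$, so there are $O(Ls/q)$ trapezoids.
\item Every trapezoid meets $O(qL)$ regions of $I$.
\end{enumerate}

Call a track \emph{short} if it has at most $L^4$ trapezoids. By (a) and Observation~\ref{obs:track}$(i)$, there are $O(L^9s/q)$ short tracks at scale $q$. By (a) and (b), the tracks of the regions of $I\setminus S_q$ have total length $O(L^2s)$. So only $O(s/L^2)$ of these regions have a track that is not short.

A region $o\in I$ is \emph{regular} if at every scale $q$ it is not in $S_q$, its track $T$ is short, and it belongs to the state $Q(T)$ of Lemma~\ref{lem:trackstate}. The last condition excludes two regions per short track. Since $q\ge L^{11}$, each scale excludes $O(s/L^2)$ regions in total. Hence at least $s/2$ regions are regular.

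\smallskip\noindent{\bf Common and rare regions.}
Let $o$ be regular, with track $T$ at scale $q$. Put
\[
Q_q^+(o)=\{o'\in Q(T): r(o')\ge r(o)\},\qquad
Q_q^-(o)=\{o'\in Q(T): \ell(o')\le\ell(o)\}.
\]
These are proper states contained in $P$. We say that $o$ is \emph{common} at scale $q$ if both are large, and \emph{rare} otherwise.

\begin{claim}
\label{claim:rare}
The regular regions that are rare at scale $q$ are covered by $O(L^9s/q)$ small proper states. Each of these states is contained in $Q(T)$ for some track $T$ at scale $q$.
\end{claim}
\begin{proof}
Fix a short track $T$. Among the regular regions $o$ with track $T$ for which $Q_q^+(o)$ is small, take the one with the least $r(o)$. Its state $Q_q^+(o)$ contains all the others. Symmetrically, one state covers those for which $Q_q^-(o)$ is small. So two states per short track suffice.
\end{proof}

Label each regular region by the largest scale at which it is rare, or by $0$ if it is common at every scale. Let $I'$ be the set of regions with the most frequent label. Then $|I'|\gtrsim s$. We distinguish two cases.

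\smallskip\noindent{\bf Case 1: the label is the largest scale.}
This scale exceeds $s/2$. By Claim~\ref{claim:rare}, $I'$ is covered by $O(L^9)$ small proper states. We take the one that contains the most regions of $I'$, together with the cell $P$.

\smallskip\noindent{\bf Case 2: any other label.}
Let $q$ be twice the label, or the smallest scale if the label is $0$. Every region of $I'$ is common at scale $q$. From now on, the words clear, root and track refer to this scale.

We first cover $I'$ by $\lesssim s/q$ small proper states, each consisting of clear regions with the same root. If the label is $0$, we use one-element states; there are at most $s\le2L^{11}s/q$ of them. Otherwise we use Claim~\ref{claim:rare} at scale $q/2$. The regions of each of these states avoid the spines of $S_{q/2}\cup D$ and lie in the same gap between them on the axis. The same is then true for $S_q\cup D$, because $S_q\subseteq S_{q/2}$.

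Assign each region of $I'$ to one covering state that contains it. A \emph{group} is a maximal set of regions of $I'$ with the same assigned state and the same track. By Observation~\ref{obs:track}$(i)$, each state gives at most $L^8$ groups. So the number $g$ of groups satisfies $g\lesssim s/q$.

Discard the groups with fewer than $|I'|/(2g)$ members. At least half of $I'$ remains, and each remaining group has $\gtrsim q$ members. Every member of a group meets every trapezoid of the group's track. Thus (b) has two consequences. First, each group has $\lesssim q$ members, so $\gtrsim s/q$ groups remain. Second, each trapezoid is in the tracks of $\lesssim1$ remaining groups. As the tracks are short, we can greedily select groups $G_1,\dots,G_m$ with pairwise disjoint tracks $T_1,\dots,T_m$, where $m\gtrsim s/q$.

Let $P_i$ be obtained from the state assigned to $G_i$ by shrinking its two intervals to the smallest ones that contain the end coordinates of $G_i$. Then $P_i$ is a small proper state containing $G_i$. By Observation~\ref{obs:track}$(ii)$, all its regions have track $T_i$.

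It remains to choose the stand-ins. Let $a_i$ be the member of $G_i$ that extends farthest to the right, and $a_i'$ the one that extends farthest to the left. Both are common at scale $q$, so $Q_q^+(a_i)$ and $Q_q^-(a_i')$ are large. The net of $P$ therefore contains regions $h_i\in Q_q^+(a_i)$ and $h_i'\in Q_q^-(a_i')$. They are clear and have track $T_i$. Moreover, the $x$-range of every region of $P_i$ is contained in
\[
[\ell(a_i'),\,r(a_i)]\subseteq[\ell(h_i'),\,r(h_i)].
\]
Lemma~\ref{lem:fence} gives a set $F$ of at least $m/34$ indices, and cells $C_i\supseteq P_i$ for $i\in F$ with pairwise disjoint hulls. Finally,
\[
\sum_{i\in F}|I_0\cap P_i|\ \ge\ \sum_{i\in F}|G_i|\ \gtrsim\ \frac sq\cdot q\ =\ s.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:stab}, it suffices to analyze the algorithm of Section~\ref{sec:states}. Its running time is given by Lemma~\ref{lem:time}. Let $\Lambda_1$ bound the ratio of step~$(ii)$, and let $\Lambda_2$ bound the loss in Lemma~\ref{lem:structure}. Put $\Lambda=\Lambda_1\Lambda_2=L^{O(1)}$.

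We show by induction on $d$ that every proper state $P$ with $|P|\le M^d$ satisfies
\[
|A(P)|\ge|I_0\cap P|/\Lambda^d .
\]
This is clear if $|P|\le1$, which covers $d=0$, and also if $I_0\cap P=\emptyset$. Otherwise, take the cells $C_i$ and the states $P_i$ of Lemma~\ref{lem:structure}. Each $P_i$ is small, so $|P_i|\le M^{d-1}$. By induction, the hull of $C_i$ has weight at least $|A(P_i)|\ge|I_0\cap P_i|/\Lambda^{d-1}$. These hulls form a packing. Hence
\[
|A(P)|\ \ge\ \frac1{\Lambda_1}\sum_i\frac{|I_0\cap P_i|}{\Lambda^{d-1}}\ \ge\ \frac{|I_0\cap P|}{\Lambda^{d}} .
\]
The state $\Gamma$ is proper, and we may take $d=\lceil(\log n)/b\rceil$ for it. This gives the ratio $(\log n)^{O(\log n/b)}$, which also absorbs the loss in Lemma~\ref{lem:stab}. For the last statement of the theorem, take $b=\lceil\sqrt{\log n}\,\rceil$.
\end{proof}

\noindent{\bf Remark.}
The proof uses Theorem~\ref{thm:quasi} as a black box. Suppose that its running time could be lowered to $2^{O(\log^{1+\delta}m)}N^{O(1)}$, for some $0<\delta<1$, with a polylogarithmic ratio. We could then take $b=\lceil(\log n)^{1/(1+\delta)}\rceil$. The ratio in polynomial time would improve to $2^{O((\log n)^{\delta/(1+\delta)}\log\log n)}$.

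\section{The Quasi-Polynomial Subroutine}
\label{sec:quasi}

In this section we prove Theorem~\ref{thm:quasi}. We follow the approach of Adamaszek, Har-Peled and Wiese~\cite{AHW19}. Their algorithm has a much better ratio than we need. What matters for us is that the exponent of $m$ is only $O(\log m)$, so we include a proof.

We use the separator theorem of Lipton and Tarjan~\cite{LT79} in the following form. Every planar graph with $t$ vertices and nonnegative vertex weights has a set of $O(\sqrt t)$ vertices whose removal leaves components with at most $2/3$ of the total weight each.

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Put the $m$ regions in general position. As in Lemma~\ref{lem:stab}, we may assume that they are unweighted, at a loss of $O(\log m)$. Let $K=\lceil\log m\rceil$ and $k=c_0K$, where $c_0$ is an integer constant chosen below. If $m$ is below a suitable constant, we use brute force. So we may assume that $K$ is large, and in particular that $k\le K^2$.

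\smallskip\noindent{\bf The algorithm.}
Let $H$ be the intersection graph of the regions. For a set $X$ of regions and a set $Z$ of trapezoids, let $X-Z$ be the subgraph induced by the regions of $X$ that meet no trapezoid of $Z$. Let $\mathcal F$ be the family of the vertex sets of all components of the graphs $H-O$, over all sets $O$ of at most $k$ trapezoids. Then $|\mathcal F|=m^{O(k)}$.

For $X\in\mathcal F$, in order of increasing size, let $A'(X)$ be the largest of the following packings:
\begin{itemize}
\item a single region of $X$;
\item the union of the packings $A'(X')$ over the components $X'$ of $X-Z$, where $Z$ is any set of at most $k$ trapezoids for which all these components are members of $\mathcal F$ different from $X$.
\end{itemize}
We return the union of $A'(X)$ over the components $X$ of $H$. This takes time $m^{O(\log m)}N^{O(1)}$.

\smallskip\noindent{\bf One step of the analysis.}
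Let $I$ be a maximum packing. Call $X$ \emph{good} if it is a component of $H-O$, where $O$ is a set of at most $k$ trapezoids with disjoint interiors, whose tops and bottoms lie on spines of $I$ or on the box. The components of $H$ are good.

Let $X$ be good, with the set $O$ as above, and put $J=I\cap X$. Suppose that $|J|>K^2$. Apply Lemma~\ref{lem:sample} with $p=K^2/|J|$ and $h=c_1(\log K)/p$, for a large absolute constant $c_1$. Together with Markov's inequality, it gives a set $S\subseteq J$ with $|S|\le3K^2$ for which every free trapezoid meets $O(|J|\log K/K^2)$ regions of $J$.

The free trapezoids and the members of $O$ are the \emph{faces} of the decomposition. There are $O(K^2)$ of them. Join two faces if they share a boundary arc of positive length. The resulting \emph{face graph} is planar.

Assign each region of $J$ to one face that it meets. We apply the separator theorem twice: once with each face weighted by the number of regions assigned to it, and once with weight $1$ on each member of $O$. Let $Z$ be the union of the two separators. Then $|Z|\le c_2K$ for an absolute constant $c_2$, and we choose $c_0\ge3c_2$. The faces in $Z$ meet at most $\eta|J|$ regions of $J$, where $\eta=O(\log K/K)$.

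Consider a point that lies in no face of $Z$. Walking around it shows that all faces containing it belong to one component of the face graph with $Z$ removed. It follows that a connected set avoiding the faces of $Z$ meets faces from only one such component.

Let $X'$ be a component of $X-Z$. The union of its regions is connected, so the faces it meets lie in one component $\Phi$ of the face graph with $Z$ removed. Therefore $|I\cap X'|\le\frac23|J|$, and in particular $X'\ne X$. Put $O'=Z\cup(O\cap\Phi)$. Then $|O'|\le c_2K+\frac23k\le k$, and the members of $O'$ are faces of one decomposition.

We claim that $X'$ is a component of $H-O'$. Its regions avoid $O'$. Suppose that a region $o$ avoids $O'$ and intersects a region of $X'$. Since $o$ avoids $Z$, it meets only faces of $\Phi$. It therefore avoids all of $O$. So $o\in X$, and then $o\in X'$. This proves the claim. Thus every component of $X-Z$ is good, and $Z$ is one of the choices tried by the algorithm.

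\smallskip\noindent{\bf The ratio.}
If $X$ is good and $|I\cap X|\le K^2$, then $|A'(X)|\ge1\ge|I\cap X|/K^2$. By induction on $d$, the step above shows that every good $X$ with $|I\cap X|\le(3/2)^dK^2$ satisfies
\[
|A'(X)|\ge(1-\eta)^d\,|I\cap X|/K^2 .
\]
We may take $d=O(K)$, and then $(1-\eta)^d\ge K^{-O(1)}$. Summing over the components of $H$ completes the proof.
\end{proof}

\section{Applications}
\label{sec:applications}

We now give some consequences of Theorem~\ref{thm:main}. Throughout this section, $\rho(n)=2^{O(\sqrt{\log n}\,\log\log n)}$.

\smallskip\noindent{\bf Segments and convex sets:}
Line segments, convex polygons and $x$-monotone polygonal paths are all vertically convex. The same bound holds for curved convex sets, provided that we are given a rational point in each set and in each nonempty pairwise intersection. Indeed, replacing each set by the convex hull of the points given for it preserves the intersection graph.

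\begin{theorem}
Maximum Weight Independent Set has a polynomial-time $\rho(n)$-approximation for $n$ line segments, for $n$ convex polygons, and for $n$ $x$-monotone polygonal paths in the plane.
\end{theorem}

\smallskip\noindent{\bf Plane subgraphs of geometric graphs:}
Consider a graph drawn with straight edges, with no three vertices collinear. Shorten every edge slightly at both ends. Two of the resulting segments then intersect exactly when the corresponding edges cross.

\begin{theorem}
Given such a drawing with $n$ weighted edges, a crossing-free subgraph whose weight is within a factor $\rho(n)$ of the maximum can be found in polynomial time.
\end{theorem}

\smallskip\noindent{\bf Coloring:}
Suppose that $\Gamma$ can be partitioned into $\chi$ packings. Then any $n'$ of its regions contain a packing of size at least $n'/\chi$. We repeatedly apply Theorem~\ref{thm:main} with unit weights and remove the packing it finds. Each round removes at least a $1/(\rho(n)\chi)$ fraction of the remaining regions, so there are $O(\rho(n)\chi\log n)$ rounds. The logarithmic factor is absorbed in $\rho(n)$.

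\begin{theorem}
Given $n$ connected, vertically convex polygonal regions, their intersection graph can be colored in polynomial time with at most $\rho(n)$ times the minimum number of colors.
\end{theorem}

\section{Conclusion}
\label{sec:conclusion}

We showed that vertically convex regions can be packed within a factor $n^{o(1)}$ of the optimum in polynomial time, however they pierce one another. The ratio is still far from the constants known for non-piercing regions. We do not obtain a polylogarithmic ratio, and this remains open even for segments. Our algorithm loses a polylogarithmic factor in each of $O(\sqrt{\log n})$ rounds. Reaching a polylogarithmic ratio in this way would require either far fewer rounds or rounds that lose almost nothing.

Our result also does not cover arbitrary polygons, or string graphs in general. Vertical convexity is essential in two places. In Lemma~\ref{lem:trackstate}, it lets us impose a long track with a constant number of conditions. In Lemma~\ref{lem:fence}, it ensures that a stand-in can replace a region if it merely reaches at least as far. It would be interesting to know whether some other sweep of the plane can play the role of the vertical line for general curves.

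\end{document}
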